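\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\QED}{\hfill$\Box$}
\newcommand{\A}{\mathcal{A}}
\newcommand{\myA}{\mathsf{A}}
\newcommand{\myB}{\mathsf{B}}
\newcommand{\myD}{\mathsf{D}}
\newcommand{\myE}{\mathsf{E}}
\newcommand{\myH}{\mathsf{H}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\mysec}[1]{\vspace{2ex}\noindent{\Large\bf #1}\par\nopagebreak\vspace{1ex}}
\newcommand{\stmt}[2]{\par\smallskip\noindent{\bf #1}\ \ {\sl #2}\par\smallskip}

\begin{document}

\begin{center}
{\large\bf Numbers games without numbers and a Dynkin diagram classification\\
of simplicial oriented matroids of rank at least six}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A numbers game of finite type is a walk through the chambers of a reflection
arrangement. Such a game can be played on any arrangement whose chambers are
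simplices, even one made of pseudo-hyperplanes, where no numbers are available.
Combinatorial reasoning is used to show that in rank at least six the numbers
can always be recovered, and that the amplitudes are integers: every irreducible
simplicial oriented matroid of rank at least six is realized by a
crystallographic arrangement. With a theorem of Cuntz and Heckenberger, this
gives a complete classification. The examples are the restrictions of Weyl
arrangements, namely $\myA_n$, the arrangements between $\myD_n$ and $\myB_n$,
and seven arrangements coming from $\myE_6$, $\myE_7$ and $\myE_8$. The same
list classifies real simplicial arrangements of these ranks up to linear
isomorphism. The key step shows that in rank at least five, at most four
hyperplanes can meet in codimension two.

\begin{center}
{\small{\bf Keywords:} numbers game, Dynkin diagram, simplicial arrangement,
oriented matroid, Weyl groupoid}

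{\small{\bf AMS Subject Classification:} 52C40, 52C35 (20F55, 17B22)}
\end{center}
\end{abstract}

\mysec{1.\ \ Introduction}

In the numbers game of Mozes \cite{Mozes}, real numbers $\lambda_j$ are placed
on the nodes of a graph. The player picks a node $i$ with $\lambda_i>0$ and
replaces each $\lambda_j$ by $\lambda_j-M_{ij}\lambda_i$, where $M$ is a fixed
matrix of ``amplitudes.'' Donnelly and Eriksson \cite{DE} proved that if a
single game from a nonzero dominant position terminates, then a connected graph
must be a Dynkin diagram of finite type. For the real amplitudes allowed by
Eriksson's theory of strong convergence \cite{Eriksson}, it must be the graph of
a finite Coxeter group. In these cases a game is a shortest walk through the
chambers of a reflection arrangement, and the nodes are the walls of the current
chamber.

For such walks to form a game on $n$ nodes, it is enough that every chamber be a
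simplex. So any {\em simplicial} hyperplane arrangement carries a terminating,
strongly convergent numbers game, with amplitudes that vary from chamber to
chamber. A simplicial arrangement of pseudo-hyperplanes, that is, a simplicial
oriented matroid, carries the same kind of game with no numbers at all. This
paper asks whether the Dynkin diagram classification survives in that
generality. The question is the classification problem for simplicial
arrangements, which goes back to Melchior \cite{Melchior} and became prominent
with Deligne's $K(\pi,1)$ theorem \cite{Deligne}.

We solve the problem in every rank $n\geq 6$, without assuming symmetry,
integrality, or realizability. Our first main result (Theorem 2.1) says that in
an irreducible simplicial oriented matroid of rank at least five, at most four
hyperplanes meet in codimension two. The arrangement $\myH_4$ shows that this
fails in rank four. The idea of the proof is that five such hyperplanes would
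force a triangulated two-sphere inside their intersection to have nonpositive
total curvature.

Our second main result (Theorem 4.1) is a coordinatization theorem. In rank at
least six, every irreducible simplicial oriented matroid is realizable, and its
game is a numbers game with amplitudes $0$, $-1$ and $-2$. As with the
Veblen--Young theorem for projective spaces, coordinates come from the dimension
alone. In rank three there are simplicial arrangements of pseudolines that cannot
be stretched \cite{Cuntz27}. Our third main result (Theorem 5.1) is the resulting
list: every example is a restriction of the Weyl arrangement of a Dynkin diagram.

Simplicial arrangements of ranks three and four were catalogued by Gr\"unbaum
\cite{Grunbaum} and by Gr\"unbaum and Shephard \cite{GS}. They are still being
studied \cite{Geis}, \cite{JP}, and new examples are still being found
\cite{Silva}. The closest earlier results classify real simplicial arrangements
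of arbitrary rank under an extra hypothesis. Cuntz and Heckenberger \cite{CH}
treated the crystallographic ones, which correspond to finite Weyl groupoids
\cite{CuntzCryst}. Cuntz and M\"ucksch \cite{CM} treated the supersolvable ones,
and we borrow their Coxeter graphs of chambers. Theorems 2.1 and 4.1 are proved
by hand. Theorem 5.1 uses the computer-assisted classification of \cite{CH}. We
do not obtain a classification in ranks three, four or five.

\mysec{2.\ \ Definitions and statement of first main result}

An {\em arrangement} $\A$ of rank $n$ is a finite, essential, centrally symmetric
arrangement of distinct pseudospheres in $S^{n-1}$. Equivalently, it is a simple
oriented matroid of rank $n$, taken up to reorientation. We use the basic theory
as presented in \cite{BLSWZ}. The members of $\A$ are called {\em hyperplanes}.
A {\em real} arrangement is one given by linear hyperplanes in $\mathbb{R}^n$.
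The maximal cells are {\em chambers}, and the {\em walls} of a chamber are the
hyperplanes supporting its facets. We call $\A$ {\em simplicial} if each chamber
is a simplex.

A {\em flat} $X$ is the set of all hyperplanes containing some intersection of
hyperplanes, and its {\em rank} $r$ is the codimension of that intersection. The
smallest flat containing a set $S$ is written $\spn{S}$. A flat is itself an
arrangement of rank $r$. The {\em restriction} $\A/X$ is the arrangement of rank
$n-r$ cut out on the intersection. Its hyperplanes correspond to the flats of
rank $r+1$ containing $X$, which we call the {\em pages} of $X$. If $\A$ is
simplicial, then so are $X$ and $\A/X$. An arrangement is {\em reducible} if it
is the disjoint union of two nonempty flats whose ranks add up to its rank. In
that case each irreducible flat lies in one of the two parts. An arrangement of
rank two is irreducible exactly when it has at least three hyperplanes.

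Let $\A$ be simplicial, and label the walls of a chamber $C$ by
$I_n=\{1,\ldots,n\}$. For $J\subseteq I_n$, the {\em $J$-residue} of $C$ consists
of the chambers containing the face of $C$ cut out by the walls in $J$. These
correspond bijectively to the chambers of the flat $\spn{J}$, and every flat
arises in this way. Set
\[m_{ij}(C):=|\spn{i,j}|.\]
The $\{i,j\}$-residue is a {\em polygon} of $2m_{ij}(C)$ chambers. Let $Ci$ be
the chamber across wall $i$. The common wall keeps the label $i$, and the other
wall of $Ci$ in $\spn{i,j}$ gets the label $j$. For $n\geq 3$ the sphere is
simply connected, so every closed walk through adjacent chambers is generated by
backtracking and polygons. Polygons have even length, so all chambers are
labelled consistently.

The {\em graph} $\Gamma(C)$ has node set $I_n$, with $i\sim j$ when
$m_{ij}(C)\geq 3$. Note that $m_{ij}(Ci)=m_{ij}(C)$. If $i\not\sim j$, then
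$Cij=Cji$, and wall $j$ is the same hyperplane at $C$ and at $Ci$.

To play the {\em game} on $\A$, fix a target chamber. At a chamber $C$, the
player may fire any node $i$ whose wall separates $C$ from the target, and then
moves to $Ci$. Every game from $C$ reaches the target in the same number of
moves. Our first main result limits the polygons that occur in this game.

\stmt{Theorem 2.1}{In an irreducible simplicial arrangement of rank at least
five, every flat of rank two has at most four hyperplanes.}

\mysec{3.\ \ Proof of first main result}

From now on, arrangements are simplicial unless obtained by deleting hyperplanes.
An arrangement of rank three is a triangulation of $S^2$ by {\em lines}. A
{\em point} is an antipodal pair of vertices. The {\em multiplicity} of a vertex
or point is the number of lines through it, and we speak of double, triple and
quadruple vertices.

\underline{Step 1: Connectedness.} For real arrangements, facts of the following
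kind appear in \cite{CM}. We give proofs that use no coordinates.

\stmt{Lemma 3.1}{Let $C$ be any chamber of $\A$. (1) $\A$ is irreducible if and
only if $\Gamma(C)$ is connected. In particular, an irreducible arrangement of
rank three has no two adjacent double vertices. (2) If $i\not\sim j$ at $C$, then
$j$ has the same neighbors at $Ci$ as at $C$. (3) Every restriction of an
irreducible arrangement is irreducible.}

{\em Proof.} Suppose a triangle in rank three has two double vertices on a line
$K$, and has third vertex $z$. The triangle across $K$ is bounded by the same
three lines, so its third vertex is $-z$. Every line missing $z$ must cross the
lune formed by these two triangles, and so equals $K$. Hence all vertices on $K$
are double.

Now suppose $I_n=J\sqcup J'$ with no edges between $J$ and $J'$. The preceding
paragraph shows that this remains true after crossing any wall, and the flats
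$\spn{J}$ and $\spn{J'}$ do not change. So these two flats contain all
hyperplanes, and $\A$ is reducible. Conversely, the walls of $C$ meet both parts
of a reducible arrangement, and walls in different parts are not adjacent. This
proves (1).

For (2), let $k$ be a third node. If $k\not\sim i$, then walls $j$ and $k$ do not
change. If $k\sim i$, then at either chamber $j\sim k$ holds exactly when
$\spn{i,j,k}$ is irreducible.

For (3) it suffices to restrict to a wall $i$ of $C$. The facet of $C$ is a
chamber of the restriction. Nodes $j$ and $k$ are adjacent there when the line
$i$ has at least three points in $\spn{i,j,k}$. This holds if $j\sim k$. It also
holds if $j\sim i\sim k$. For otherwise every line passes through one of the two
points of the line $i$, and the line $j$ has two adjacent double vertices. So the
graph of the facet is connected.\QED

\underline{Step 2: Thick and thin pages.} Let $X$ be an irreducible flat. Call a
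page of $X$ {\em thick} if it is irreducible, and {\em thin} otherwise. A thin
page consists of $X$ and one more hyperplane.

\stmt{Lemma 3.2}{Let $Z$ be a flat properly containing $X$. (1) If $Z$ is
irreducible, then every chamber of $Z/X$ has a thick wall. (2) If $Z/X$ is
irreducible and has a thick hyperplane, then $Z$ is irreducible. (3) Two thick
pages span an irreducible flat.}

{\em Proof.} A chamber of $Z/X$ is a face of a chamber of $Z$ at which
$X=\spn{J}$. The page $\spn{J,a}$ is thick exactly when $a$ has a neighbor in
$J$, so (1) follows from Lemma 3.1. If $Z$ is reducible, then all thick pages in
$Z$ lie in the part containing $X$. This gives (2) and (3).\QED

When $Z/X$ has rank three, Lemmas 3.1 and 3.2 give two rules.
\begin{itemize}
\item[(T1)] If two consecutive lines at a vertex are thin, then all lines at that
vertex are thin.
\item[(T2)] Two thick lines never meet at a double vertex.
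\end{itemize}

\underline{Step 3: Stars.} Let $v$ be a vertex of multiplicity $m$ in an
irreducible arrangement of rank three. The {\em star} of $v$ is the union of the
$2m$ triangles at $v$, and its boundary is the {\em link}. The link follows one
line through a double vertex and changes lines at any other vertex. So the
nondouble vertices cut it into {\em sides}, each with one or two edges by Lemma
3.1. The star is a chamber of the arrangement obtained by deleting the lines
through $v$. Therefore distinct sides lie on distinct lines, and no three of
these lines are concurrent.

\stmt{Lemma 3.3}{Suppose $m\geq 5$. Then each line through $v$ has at least three
other points. If each has exactly three, then on each of these lines exactly one
of the two neighbors of $v$ is double.}

{\em Proof.} Let $v$ have $d$ double neighbors. Then $d\leq m$, and there are
$2m-d\geq 5$ sides. If a line through $v$ has $t$ other points, then
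$2m-d\leq 2t$, and the inequality is strict when the line contains a double
neighbor of $v$. So $t\geq 3$. If $t=3$ for every line, then $2m-d\leq 6$ forces
$d>0$, and hence $2m-d\leq 5$. Thus $m=d=5$. The ten neighbors are alternately
double and nondouble, so opposite neighbors differ.\QED

Let $u,v,w$ be consecutive vertices on a line $L$. In each hemisphere bounded by
$L$, the link of $v$ is a path from $u$ to $w$ with $m$ edges. We call it a
{\em half-link} and cut it into sides in the same way. The half of the star that
it bounds is a chamber of the arrangement obtained by deleting the lines through
$v$ other than $L$. Since $L$ is a wall of that chamber, we obtain:

\stmt{Lemma 3.4}{The lines of distinct sides of a half-link meet $L$ in distinct
points, none of them $\pm v$. Each side has at most two edges, and a side with a
double endpoint has only one.}

\underline{Step 4: Flats with few pages.}

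\stmt{Lemma 3.5}{Let $Z$ be irreducible of rank four, and let $X$ be a flat of
rank two with at least five hyperplanes. Then $X$ has at least four pages. If it
has exactly four, then all are thick.}

{\em Proof.} Suppose not. The pages are cyclically ordered. There are at least
three by Lemma 3.1, and no two consecutive pages are thin by Lemma 3.2.

For $H\in X$ we work in the irreducible rank three arrangement $Z/H$, whose lines
are thick or thin as pages of $H$. The flat $X$ appears as a thick line $L$, and
the points of $L$ are the pages of $X$. Every other line passes through exactly
one of these points. The lines through a page $Y$ correspond, in cyclic order, to
the points of the line $H$ in the arrangement $Y$, with thin lines corresponding
to double points.

So a thin page is a double point of $L$, and its second line is thin. A thick
page lies on at least three lines besides $L$, by Lemma 3.3. Call the first and
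last of these its {\em outer} lines. The same lemma gives:
\begin{itemize}
\item[$(*)$] If the half-links at a thick page have at most four edges for every
$H\in X$, then they have exactly four, and one outer line is thick while the
other is thin.
\end{itemize}

{\em Case 1: there are four pages, and two are thin.} Take consecutive vertices
$b,v,b'$ on $L$ with $b$ and $b'$ double, and let $B$ and $B'$ be their thin
lines. By Lemma 3.4, a half-link of $v$ has at most three sides and at most four
edges. By $(*)$ it is a path $b,p,d,p',b'$, where $p,d,p'$ lie on one line $S$.
We may assume that the line $vp$ is thin and $vp'$ is thick. Rule (T1) at $p$
shows that $S$ is thin. The line $B$ meets $S$ at $p$, so it misses $p'$. Thus
$p'$ is a triple vertex on the thin lines $S$ and $B'$ and the thick line $vp'$.
This contradicts (T1).

{\em Case 2: there are three pages, or there are four and exactly one is thin.}
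With three pages, let $v$ be a vertex at any thick page. With four, let the
vertices on $L$ be $b,u,v,w,-b,-u,-v,-w$ in order, where $b$ is double and has
thin line $B$. In both situations $u$ and $w$ denote the neighbors of $v$ on $L$.

We claim that each half-link of $v$ has only two sides. By Lemma 3.4 we need only
exclude a side on $B$. In the given open hemisphere, let $e$ and $e'$ be the
first and last vertices of $B$ as it runs from $b$ to $-b$. They are distinct,
because $u$ is not double. Since $b$ is double, $e'$ is adjacent to $-u$, and so
lies on a line through $u$. The lines through $u$ cross $B$ in their order at
$u$. The last of them carries the first side of the half-link, so that line
crosses $B$ at $e'$. It separates $v$ from the part of $B$ before $e'$.
Similarly, the line of the last side separates $v$ from the part of $B$ after
$e$. So no edge of $B$ lies in the half-link, and the claim holds.

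By $(*)$, there are three lines $K_1,K_2,K_3$ through $v$ besides $L$, with $K_1$
thick and $K_3$ thin. They occur in opposite orders in the two hemispheres. In
the hemisphere that we call upper, the half-link of $v$ is
\[u,\ d,\ p,\ d',\ w,\qquad\mbox{with } d\in K_1 \mbox{ and } d'\in K_3
\mbox{ double}.\]
Since $w$ is adjacent to $d'$, it is not double, so it is a thick page. Let
$S_1,\ldots,S_t$ be the lines through $w$ besides $L$, in order, with
$d'\in S_1$. Here $t\geq 3$. In the lower hemisphere $S_t$ meets $K_1$ at a
double vertex, so $S_t$ is thin by (T2). Likewise the line through $u,d,p$ is
thin.

Let $q$ be the neighbor of $d'$ opposite to $v$. It is adjacent to $p$ and $w$,
so $q\in S_2$. The line $pq$ passes through neither $v$ nor $w$. It is therefore
the line $udp$ or the line $B$, and so is thin. It is consecutive to $K_3$ at
$q$, so $S_2$ is thin by (T1). Since $L$ is thick, (T1) at $w$ now gives
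$t\geq 4$.

A half-link of $w$ has $t+1\geq 5$ edges. With three pages this contradicts Lemma
3.4. With four pages, the same lemma shows that $t=4$ and that the lower
half-link of $w$ is
\[v,\ c,\ f,\ c',\ g,\ -b.\]
Here $c$ and $c'$ are double, $v,c,f$ lie on $K_1$, the vertices $f,c',g$ lie on
a line through $u$, and $g\in B$. Also $c'\in S_2$.

Let $r$ be the neighbor of $c'$ opposite to $w$. It is adjacent to $f$ and $g$,
and it is off $L$ because $S_2$ has at least three points. The lines $fr$ and
$gr$ are distinct, and neither passes through $u$ or $w$. Since $f\notin B$, the
line $fr$ passes through $v$, so it is $K_1$. Then $gr$ must be $B$. So $r$ lies
on the consecutive thin lines $B$ and $S_2$ and on the thick line $K_1$. This
contradicts (T1).\QED

\underline{Step 5: Euler's formula.} In an arrangement of rank three, give a
triangle with vertex multiplicities $p,q,r$ the {\em curvature}
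$\kappa=\frac1p+\frac1q+\frac1r-1$. With $V$ vertices and $F$ triangles,
\begin{equation}\label{euler}
\sum\kappa=2V-F=4.
\end{equation}
This is a form of Melchior's relation \cite{Melchior}. In the irreducible case, a
triangle of positive curvature has multiplicities $(2,3,3)$, $(2,3,4)$ or
$(2,3,5)$.

Suppose that Theorem 2.1 fails for a flat $X=\spn{i,j}$ at some chamber. Enlarge
$\{i,j\}$ to a connected set of five nodes. These span an irreducible flat $Z$,
and $Z/X$ is irreducible of rank three. Every triangle of $Z/X$ has an edge on a
thick line. By Lemmas 3.2 and 3.5, a vertex on a thick line is double, or is
quadruple with all four lines thick, or has multiplicity at least five. Call a
vertex {\em special} if it has multiplicity five and lies on a thick line.

Consider a triangle of positive curvature. The lines at its triple vertex are
thin, so the opposite line is thick. The nondouble vertex on that line lies on
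both a thick and a thin line, and so is special. Hence the triangle has type
$(2,3,5)$ and $\kappa=1/30$.

For each triangle having special vertices, share its curvature equally among
them. No share exceeds $1/30$. Let $z$ be special. By (T1), two consecutive lines
at $z$ are thick, and they bound two opposite triangles at $z$. In each of these,
the other two vertices lie on thick lines and are not both double. So one of
them, say $x$, has multiplicity at least four.

A triangle on the edge $zx$ has curvature at most $-1/20$, $-1/10$ or $-2/5$,
according as it has one, two or three special vertices. In each case it gives $z$
at most $-1/20$. This accounts for four distinct triangles among the ten at $z$,
so $z$ receives at most $-4/20+6/30=0$. Triangles without special vertices have
$\kappa\leq 0$. This contradicts (\ref{euler}) and proves Theorem 2.1.\QED

\mysec{4.\ \ Recovering the numbers}

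A real simplicial arrangement is {\em crystallographic} \cite{CuntzCryst} if its
hyperplanes have defining forms $\pm\alpha_H$, called {\em roots}, with the
following property. For each chamber, all roots are integer combinations of the
roots of its walls. This section is devoted to the following result.

\stmt{Theorem 4.1}{Every irreducible simplicial arrangement $\A$ of rank
$n\geq 6$ has the oriented matroid of a crystallographic arrangement. The roots
can be chosen so that, if $\alpha_1^C,\ldots,\alpha_n^C$ are the roots of the
walls of $C$ that are positive on $C$, then
\begin{equation}\label{fire}
\alpha_j^{Ci}=\alpha_j^C-M_{ij}(C)\,\alpha_i^C,
\end{equation}
where $M(C)$ is a generalized Cartan matrix with off-diagonal entries in
$\{0,-1,-2\}$.}

To see the numbers, choose a vector $\xi$ with $-\xi$ in the target chamber, and
put $\lambda_j=\alpha_j^C(\xi)$. Node $i$ may be fired exactly when
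$\lambda_i>0$, and (\ref{fire}) is the firing rule of \S 1. For the rest of this
section, $\A$ is as in Theorem 4.1.

\underline{Step 1: Flats of rank three.} For $0\leq k\leq n$, let $\myD_n^k$ be
the real arrangement defined by the forms $x_p\pm x_q$ for $p<q$ together with
$x_1,\ldots,x_k$. So $\myD_n^0=\myD_n$ and $\myD_n^n=\myB_n$.

The matroid of $\myD_3^k$ has only one real realization, up to linear maps and
rescaling of the forms. Indeed, the six forms $x_p\pm x_q$ are determined by a
projective frame, and $x_p$ spans the intersection of the spans of
$\{x_p\pm x_q\}$ and $\{x_p\pm x_r\}$. We say that $\myD_3^k$ is {\em rigid}.

\stmt{Lemma 4.2}{Every irreducible flat $Y$ of rank three in $\A$ is isomorphic
to some $\myD_3^k$.}

{\em Proof.} By Theorem 2.1, all multiplicities in $Y$ are at most four. For
$H\in Y$, the same theorem applies to the flat $Y/H$ of $\A/H$, so each line of
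$Y$ has at most four points.

Let $Y$ have $\ell$ lines and $t_m$ points of multiplicity $m$. Equation
(\ref{euler}) says that $t_2=3+t_4$. Counting pairs of lines and counting
incidences give
\[\tbinom{\ell}{2}=3+3t_3+7t_4,\qquad 6+3t_3+6t_4\leq 4\ell .\]
Hence $\binom{\ell}{2}\leq 14\ell/3-4$, so $\ell\leq 9$. Also
$t_4\geq\binom{\ell}{2}-4\ell+3$, so $t_4\geq 3$ when $\ell=9$. Arrangements of at
most eight pseudolines are stretchable \cite{GP}. By rigidity it is therefore
enough, when $\ell\leq 8$, to identify the matroid.

Suppose $t_4=0$. The two lines at a double vertex and the four sides of its star
form a copy of $\myD_3^0$. Since $3$ divides $\binom{\ell}{2}$ and $\ell\neq 9$,
we have $\ell=6$ or $7$. As $t_2=3$, a seventh line must pass through exactly two
of the three double points of $\myD_3^0$. This gives $\myD_3^1$.

Now suppose $v$ is a quadruple vertex. Its star has at least four sides, so
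$\ell\geq 8$. If $\ell=9$, another quadruple point lies on at least three lines
that miss $v$, and these cannot all be sides. So in any case there are exactly
four sides. The double neighbors of $v$ then lie on two alternate lines through
$v$. Each of these two lines has only one further point, and all remaining lines
pass through it. For $\ell=8$ this gives $\myD_3^2$. For $\ell=9$, the last line
joins the points $(1,0,0)$ and $(0,1,0)$ of $\myD_3^2$. It cannot meet the other
lines through these points again. This determines its position and gives
$\myD_3^3$.\QED

Call a rank two flat $X$ with four hyperplanes a {\em quadruple flat}. In their
cyclic order, its hyperplanes form two {\em alternate pairs}. A thick page of $X$
is {\em hollow} if it is $\myD_3^2$, and {\em full} if it is $\myD_3^3$. In
suitable coordinates on the page, $X=\{x_1,x_2,x_1\pm x_2\}$, and the star of a
vertex of $X$ is the square $|x_1|,|x_2|\leq x_3$. The alternate pair
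$\{x_1,x_2\}$ carries the double neighbors of this vertex. We call it the pair of
{\em axes} of the page. Different pages of $X$ may have different axes. The
following facts are read off from the four arrangements $\myD_3^k$.
\begin{itemize}
\item[(a)] If $X=\spn{i,j}$ and $\spn{i,j,a}$ is thick, then $a$ is adjacent to
exactly one of $i$ and $j$, say to $i$. Throughout the $\{i,j\}$-residue we have
$m_{ai}=3$ and $m_{aj}=2$, and wall $j$ is an axis. In particular, no chamber of
$\myD_3^k$ has two quadruple vertices.
\item[(b)] If this page is hollow, then $m_{ij}(Ca)=3$. If it is full, then
$m_{ij}$, $m_{ai}$ and $m_{aj}$ are constant on the $\{i,j,a\}$-residue.
\item[(c)] Around a triple vertex of $\myD_3^k$, the multiplicities of the six
neighbors form one of the cyclic words $232323$, $242424$, $233233$, $242333$.
\end{itemize}

At a quadruple flat, the amplitudes $-1$ and $-2$ can be assigned in two ways.
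Steps 2 and 3 show that these choices can be made consistently.

\underline{Step 2: Hollow pages.} We first need a combinatorial substitute for
amplitudes. Let $p,q,k,l$ be distinct nodes at a chamber, let $W=\spn{k,l}$, and
let $C$ range over the $\{k,l\}$-residue. The pages of $W$ in $\spn{p,q,k,l}$ are
cyclically ordered. The pages $\spn{W,p}$ and $\spn{W,q}$ are consecutive and do
not depend on $C$. Order the pages linearly, with $\spn{W,p}$ first and
$\spn{W,q}$ last.

The ranks of $W$ and $\spn{p,q}$ add up to the rank of their span. So
$H\mapsto\spn{W,H}$ embeds the hyperplanes of $\spn{p,q}$, in their order, into
this chain. When $p\sim q$ at $C$, let $s_p(C)$ be the image of wall $q$ of $Cp$,
and let $s_q(C)$ be the image of wall $p$ of $Cq$.

\stmt{Lemma 4.3}{We have $s_p(C)\leq s_q(C)$, with equality exactly when
$m_{pq}(C)=3$. If $k\not\sim p$ at $C$, then $s_p(Ck)=s_p(C)$. The corresponding
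statements hold with $l$ in place of $k$ or $q$ in place of $p$.}

{\em Proof.} The two walls are the second and the next-to-last hyperplanes of
$\spn{p,q}$, which gives the first claim. If $k\not\sim p$, then $Ckp=Cpk$, and
wall $k$ of $Cp$ belongs to $W$. Crossing that wall does not change the span of
wall $q$ with $W$.\QED

\stmt{Lemma 4.4}{Suppose that at $C$ we have $m_{ij}=4$, that $a$ and $b$ are
further nodes with $a\sim i$ and $b\sim j$, and that $\spn{i,j,a}$ is hollow.
Then $\spn{i,j,b}$ is full, and the same hypotheses hold throughout the
$\{i,j,b\}$-residue of $C$.}

{\em Proof.} We first show that $a\not\sim b$ at $C$. Identify the
$\{i,j,a\}$-residue with the triangulation $\myD_3^2$. Its quadruple vertices are
the poles $N$ and $S$, where $C$ has vertex $N$. Eight meridians join the poles.
They alternate between the forms $N,P,E,P',S$ (on the axes) and $N,U,U',S$. The
vertices $P$ and $P'$ are double, and $E,U,U'$ are triple. Using subscripts $1$
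and $2$ for the two neighboring meridians, the links are
\[U:\ N,P_1,E_1,U',E_2,P_2;\qquad E:\ P,U_1,U_1',P',U_2',U_2;\qquad
P:\ N,U_1,E,U_2,\]
and symmetrically for $U'$ and $P'$.

Give the edge that forms wall $l$ of a chamber $C'$ the label $m_{lb}(C')$, and
write $[QR]$ for the label of the edge $QR$. At the vertex where walls $l$ and
$l'$ meet, the labels are the multiplicities of the neighbors of the
corresponding vertex in the flat $\spn{l,l',b}$. So they obey three rules.
\begin{itemize}
\item At a triple vertex, the labels are all $2$ or form one of the words in (c).
In particular, two consecutive labels $2$ force all labels to be $2$. Three
consecutive labels other than $2$ force the word $242333$.
\item At a pole, the labels are all $2$ or alternate between $2$ and $3$.
\item At a double vertex, opposite labels are both $2$ or both larger, by Lemma
3.1. If one opposite pair is $2,2$, then the other two labels are equal. Two
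consecutive labels are never both $4$, by (a).
\end{itemize}
By (a), every $[NP]$ is $3$ and every $[NU]$ is $2$. Hence every $[PE]$ is at
least $3$. The labels $[PU]$ are the values of $m_{ab}$ on the $\{i,j\}$-residue.
Suppose $a\sim b$ at $C$. Applying the rules at the vertices $P$ and $U$ in turn
shows that every $[PU]$ is at least $3$.

{\em At each $U$, some label $[UE]$ is at least $3$.} Otherwise $[UU']$,
$[E_1U']$ and $[E_2U']$ are all at least $3$. This forces $[U'S]=4$, which is
impossible at a pole.

{\em At each $E$, some label $[UE]$ equals $2$.} Otherwise $[EP']=4$ and
$[EU_1']=2$. The rules at $P'$ and $S$ then give $[P'S]=3$, $[U_1'S]=2$ and
$[P'U_1']=3$. So the word at $U_1'$ contains $232$, and it must be $232323$. Thus
$[U_1U_1']=3$ and $[U_1'\tilde E]=2$, where $\tilde E$ is the other vertex of
type $E$ next to $U_1$. At $U_1$ the edges to $P,E,U_1'$ now have labels other
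than $2$, so $[U_1\tilde E]=2$. But then $\tilde E$ has two consecutive labels
$2$ and also a label at least $3$, which is impossible.

It follows that the eight labels $[UE]$ alternate between $2$ and larger values
as we go around the sphere. The word at each $U$ is then $242333$. So $[PU]=4$
when $[EU]=2$, and $[PU]=3$ otherwise, for $P$ and $E$ on the same meridian. Thus
$m_{ab}$ alternates between $4$ and $3$ around the $\{i,j\}$-residue.

Apply Lemma 4.3 with $(p,q,k,l)=(a,b,i,j)$. Crossing $i$ preserves $s_b$, and
crossing $j$ preserves $s_a$. Start where $m_{ab}=4$, so that $s_a<s_b$. Crossing
$i$ makes $s_a=s_b$, so it strictly increases $s_a$. Crossing $j$ then returns us
to a chamber with $m_{ab}=4$. So $s_a$ strictly increases around a closed
polygon, which is absurd. Therefore $a\not\sim b$ at $C$.

Now apply Lemma 4.3 with $(p,q,k,l)=(i,j,a,b)$. By Lemma 3.1, we have $i\sim j$,
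$a\not\sim j$ and $b\not\sim i$ at each of $C,Ca,Cb,Cab$. Since $m_{ij}(Ca)=3$,
\[s_i(Cb)=s_i(C)<s_j(C)=s_j(Ca)=s_i(Ca)=s_i(Cab)\leq s_j(Cab)=s_j(Cb).\]
Hence $m_{ij}(Cb)=4$, and $\spn{i,j,b}$ is full by (b). In this reflection
arrangement, the walls labelled $i$ of $Cj$ and $Cbj$ are mirror images in wall
$b$ of $C$. They span the same flat with it, so $s_j(Cb)=s_j(C)$. The weak
inequality above is therefore an equality, and $m_{ij}(Cab)=3$. So $\spn{i,j,a}$
is hollow at $Cb$.

The hypotheses thus persist when we cross $b$. By (a), they also persist when we
cross $i$ or $j$.\QED

\underline{Step 3: Long and short hyperplanes.}

\stmt{Lemma 4.5}{Let $X$ be a quadruple flat, and let two adjacent chambers of
$\A/X$ be separated by a thin or full page. If one of them has no thick wall with
a given pair of axes, then neither has the other. The same holds in $Z/X$ for any
flat $Z\supset X$.}

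{\em Proof.} Write $X=\spn{i,j}$ at a chamber $C$ having the first chamber as a
face, with wall $i$ in the given pair. By (a), the hypothesis says that $i$ is
the only neighbor of $j$. Let $\spn{i,j,l}$ be the separating page. Then
$m_{ij}=4$ throughout the $\{i,j,l\}$-residue. The hypothesis persists when we
cross $j$, when we cross $i$ (by (a)), and when we cross $l$ (by Lemma 3.1). The
chamber opposite $C$ in this residue has the same walls $i$ and $j$ as $C$, and
it has the second chamber as a face. The argument is unchanged inside $Z$.\QED

\stmt{Lemma 4.6}{One alternate pair in each quadruple flat can be declared
{\em long} so that the following hold. In a flat $\myD_3^2$, the long pair is the
pair of axes. In a flat $\myD_3^3$, the long pair is the pair of axes for all
three of its quadruple flats or for none of them.}

{\em Proof.} Let $X$ be a quadruple flat. Suppose first that $X$ has a hollow
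page $Y_0$, and declare the axes of $Y_0$ long. Call a thick page of $X$
{\em reversed} if its axes are the other pair. We claim:
\begin{itemize}
\item[$(\dagger)$] Every reversed page $Y$ is full, and each quadruple flat in
$Y$ has a hollow page whose axes differ from those of $Y$.
\end{itemize}
Go around the cyclically ordered pages of $X$ in $\spn{Y_0,Y}$, starting at
$Y_0$. Suppose we are at a hollow page that is not reversed. If the next page is
reversed, then by Lemma 4.4 it satisfies $(\dagger)$, and the page after it is
hollow and not reversed. If the next page is not reversed, then by Lemma 4.5 no
page up to and including the next hollow one is reversed. Continuing around the
cycle proves $(\dagger)$. In particular, the long pair does not depend on the
choice of $Y_0$.

Suppose next that $X$ has no hollow page. It has thick pages by Lemma 3.2. We
claim that they all have the same axes, and we declare these long. If the claim
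fails, then by Lemma 4.5 every chamber of $\A/X$ has thick walls with both pairs
of axes. So at some chamber $X=\spn{i,j}$ with $a\sim i\sim j\sim b$. Add a fifth
node to get a connected set, spanning a flat $Z$. By Lemma 4.5, every triangle of
$Z/X$ has two thick walls. By (\ref{euler}), $Z/X$ has a triple vertex, and this
vertex lies on a thick line. So there is an irreducible flat $Z'$ of rank four in
which $X$ has just three pages.

Every line of a full page has four points. So for $H\in X$, a full page is a
quadruple point of the line $L$ corresponding to $X$ in $Z'/H$. By Lemma 3.4, its
half-links have the form $u,d,p,d',w$ with $d$ and $d'$ double. Hence the other
two pages are also thick, and an outer line of any one page meets an outer line
of any other at a double vertex. Two of the three pages have the same axes.
Choose $H$ not to be one of those axes. Then all outer lines of these two pages
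are thick, contrary to (T2). This proves the claim.

The condition on $\myD_3^2$ holds by construction. Suppose that in a flat
$Y\cong\myD_3^3$ the long pair of some quadruple flat is not its pair of axes.
Then $Y$ is a reversed page, and $(\dagger)$ gives the same conclusion for the
other two quadruple flats.\QED

{\em Proof of Theorem 4.1.} Set $M_{ii}(C)=2$. For $i\neq j$, set $M_{ij}(C)=0$
if $m_{ij}=2$, set $M_{ij}(C)=-2$ if $m_{ij}=4$ and wall $j$ is long in
$\spn{i,j}$, and set $M_{ij}(C)=-1$ otherwise. Then $M_{ij}(Ci)=M_{ij}(C)$.

Every flat of rank three has a {\em model}, by which we mean a realization by
roots satisfying (\ref{fire}). For $\myD_3^k$ we use $\pm x_p\pm x_q$ and
$\pm 2x_1,\ldots,\pm 2x_k$. The one exception is a flat $\myD_3^3$ whose axes are
not long, where we use $\pm x_p$ in place of $\pm 2x_p$. For a reducible flat we
use a product of root systems of ranks two and one. In each model, the roots of
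an irreducible rank two flat are $\pm\{\alpha,\beta,\alpha+\beta\}$ or
$\pm\{\alpha,\beta,\alpha+\beta,\alpha-\beta\}$. In the latter case the long pair
is $\alpha\pm\beta$, by Lemma 4.6. This gives (\ref{fire}).

Assign the coordinate forms on $\mathbb{R}^n$ to the walls of one chamber of
$\A$, and transport this basis by (\ref{fire}). Crossing a wall twice changes
nothing. Around an $\{i,j\}$-polygon, each triple $(\alpha_i,\alpha_j,\alpha_k)$
evolves as in the model of $\spn{i,j,k}$, so it returns to its initial value.
Hence each chamber $C$ receives a well-defined basis $(\alpha_i^C)$, and all
these bases span the same lattice.

Consider the chambers having a given hyperplane $H$ as a wall. If two of them lie
in a common polygon, then the models show that they assign equal or opposite
forms to $H$, according as they lie on the same or opposite sides of $H$. The
chambers of $\A/H$ are connected through adjacencies, so the same holds for any
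two. Thus each side of $H$ has a well-defined root.

We claim that for every chamber $C$, the root $\alpha$ of the side of $H$
containing $C$ is a nonnegative combination of the $\alpha_i^C$. The argument is
the usual one for Coxeter groups (cf.\ \cite[\S 5.4]{Hum}). Let $C'$ be a chamber
on that side with wall $H$, and induct on the number of hyperplanes separating
$C$ from $C'$. If $C'\neq C$, some wall $G$ of $C'$ separates them. In the
polygon at $C'$ determined by $G$ and $H$, let $C''$ be the chamber that no
hyperplane of $\spn{G,H}$ separates from $C$. It is closer to $C$ than $C'$ is,
so the claim holds for the roots of its two walls in $\spn{G,H}$. By the rank two
model, $\alpha$ is a nonnegative combination of these two roots.

So the cone on which all $\alpha_i^C$ are positive is a chamber of the real
arrangement defined by the roots, and it has the same sign vector as $C$. By
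(\ref{fire}), its neighbors are the cones of the chambers $Ci$. Hence all real
chambers arise in this way. An oriented matroid is determined by the sign vectors
of its chambers, so we have realized $\A$. All roots lie in the common lattice,
so the realization is crystallographic.\QED

\mysec{5.\ \ Classification of simplicial arrangements of rank at least six}

For a connected Dynkin diagram $\mathsf{X}$ of finite type and a subdiagram
$\mathsf{J}$, let $(\mathsf{X},\mathsf{J})$ denote the restriction of the Weyl
arrangement of $\mathsf{X}$ to the flat spanned by $\mathsf{J}$. In terms of the
numbers game on $\mathsf{X}$, it lives on the space of positions that vanish on
$\mathsf{J}$. We use the following consequence of the classification in
\cite{CH}. It is stated in this form in \cite[\S 2.2]{CM}, following
\cite[Theorem 3.7]{CL}.

\stmt{Theorem (Cuntz--Heckenberger)}{An irreducible real simplicial arrangement
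of rank at least four is crystallographic if and only if it is a restriction of
an irreducible Weyl arrangement.}

\stmt{Theorem 5.1}{The irreducible simplicial arrangements of rank $n\geq 6$ are,
up to isomorphism, $\myA_n$, the arrangements $\myD_n^k$ for $0\leq k\leq n$, and
the following seven.
\[\begin{array}{l|ccccccc}
 & \myE_6 & (\myE_7,\myA_1) & (\myE_8,\myA_2) & (\myE_8,\myA_1^2)
 & \myE_7 & (\myE_8,\myA_1) & \myE_8\\ \hline
\mbox{rank} & 6&6&6&6&7&7&8\\
\mbox{hyperplanes} & 36&46&63&68&63&91&120
\end{array}\]
Every irreducible real simplicial arrangement of rank at least six is linearly
isomorphic to one of these.}

{\em Proof.} By Theorem 4.1 and the theorem just quoted, the arrangements in
question are the restrictions of irreducible Weyl arrangements. Those of rank at
least six are the ones listed; see \cite[\S 6.4 and Appendix C]{OT}.

It remains to compare a listed arrangement with another real realization of its
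oriented matroid. Each listed arrangement has a chamber whose graph is a tree.
This is clear for Weyl arrangements. For $\myD_n^k$ with $k\geq 1$, take
$0<x_1<\cdots<x_n$. The other four arise from $\myE_7$ or $\myE_8$ by restricting
once or twice to a leaf, and restricting to a leaf removes it from the graph.

Let $\phi$ be a linear isomorphism from the space of forms of the first
realization to that of the second. Say that $\phi$ is {\em correct} on a flat if
it matches the defining forms of each hyperplane of that flat, up to scalars. Say
that $\phi$ is {\em correct at} $C$ if it is correct on every flat $\spn{i,j}$ at
$C$.

Every quadruple flat lies in some $\myD_3^k$, so by rigidity it has the same
cross-ratio in both realizations. At a chamber whose graph is a tree, we can
therefore obtain a correct $\phi$ by choosing one scaling factor for each edge.

Suppose $\phi$ is correct at $C$, and consider $Y=\spn{i,j,k}$. If $Y$ is
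reducible, it is a union of flats spanned by pairs of walls, so $\phi$ is correct
on $Y$. If $Y$ is irreducible, rigidity gives a map $\psi$ that is correct on
$Y$. On the span of the forms of $Y$, the map $\psi^{-1}\phi$ is diagonal in the
basis of walls. Its eigenvalues agree along each edge of a connected graph, so it
is a scalar. Again $\phi$ is correct on $Y$. It follows that $\phi$ is correct at
every $Ci$, and hence at every chamber.\QED

\mysec{6.\ \ Comments on connections with other work}

Bj\"orner, Edelman and Ziegler \cite{BEZ} showed that an oriented matroid is
simplicial exactly when its poset of chambers is a lattice for every choice of
base chamber. So in rank at least six, Theorem 5.1 lists the irreducible oriented
matroids that share this property with the weak order of a finite Coxeter group.
By polarity, it also lists the combinatorial types of simple zonotopes of
dimension at least six that are not products. Since crystallographic arrangements
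are inductively free \cite{BC}, every irreducible real simplicial arrangement of
rank at least six is inductively free.

The hypothesis $n\geq 6$ enters the proof of Theorem 4.1 only in Lemma 4.2, where
Theorem 2.1 is applied to $\A/H$. The conclusion of that lemma fails in rank
five. For example, $(\myE_8,\myA_1^3)$ contains the flat $(\myE_6,\myA_1^3)$,
which is not one of the $\myD_3^k$. Theorem 4.1 itself fails in rank four because
of $\myH_4$. Thus five is the only rank in which we do not know whether every
irreducible simplicial arrangement is crystallographic. In that rank Theorem 2.1
still shows that each flat of rank three is a simplicial pseudoline arrangement
with multiplicities at most four. Classifying those planar arrangements seems to
be the natural next step.

\end{document}
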